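\documentclass[letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\sU}{\mathsf U}
\newcommand{\sB}{\mathsf B}
\newcommand{\sS}{\mathsf S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rmk}{Remark}

\begin{document}
\title[Solitons and radiation for NLS with a potential]{Resolution into solitons and radiation for the focusing cubic 1D NLS with a long-range potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

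\begin{abstract}
We study finite energy solutions of the focusing cubic Schr\"odinger equation on the line with an external potential. The potential may be large, may have a zero-energy resonance or infinitely many eigenvalues, and may decay like an arbitrarily small power of $|x|$. For data of any size, we prove that the asymptotic velocity exists and that the part of the solution which escapes from the potential splits into soliton clusters and outgoing radiation. The speeds and amplitudes of the moving solitons converge. For small mass, and for repulsive potentials or exponentially decaying generic potentials with at most one eigenvalue, we also identify the part left behind. This gives a complete resolution into a standing wave, free multisolitons and radiation along a set of times of density one.

The main tool is a nonlinear propagation estimate for the Zakharov--Shabat spectrum of the solution restricted to a half-line: up to summable errors, spectrum cannot be overtaken by an observer who moves more slowly than it does.
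\end{abstract}
\maketitle

\section{Introduction}

This paper describes the behavior as $t\to\infty$ of solutions to
\begin{equation}\label{nls}
 i\partial_tu+\partial_x^2u-Vu+2|u|^2u=0,\qquad u(0)=u_0\in H^1(\R).
\end{equation}
We assume that $V=V_1+V_2$ is real, that $V_1$ is a locally finite measure, that $V_2$ is a Lipschitz function tending to zero at infinity, and that for some $\alpha>0$
\begin{equation}\label{decay}
 |V_1|([x,x+1])+|V_2'(x)|\lesssim\jb x^{-1-\alpha}.
\end{equation}
These are the usual short-range and long-range classes of linear scattering theory. They contain delta potentials, every $V$ with $\jb x^\gamma V\in L^1$ for some $\gamma>1$, and $\pm\jb x^{-\alpha}$.

The soliton resolution conjecture predicts that a solution of \eqref{nls} eventually consists of a state trapped by the potential, solitons moving freely, and radiation. Solitons have arbitrarily small $H^1$ norm, so all three components can occur even for small data. When $V=0$, the solitons are encoded in the conserved spectrum of the Zakharov--Shabat operator. A potential destroys this conservation law, and a trapped state can keep changing the spectrum at a rate of order one for all time. Our approach is to localize the spectrum in space and to show that it is transported like a gas of free particles. The trapped state can then be left behind without being understood.

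\subsection{Previous work}

For data that are small in a weighted space, which excludes free solitons, modified scattering for \eqref{nls} was proved by Delort \cite{De}, Naumkin \cite{Na}, Germain, Pusateri and Rousset \cite{GPR}, and Chen and Pusateri \cite{CP1,CP2}. Our starting point is the work of Stewart \cite{St}. He assumes that $\jb x^\gamma V\in L^1$ with $\gamma>2$, that $H=-\partial_x^2+V$ has no eigenvalues, and that the solution vanishes at zero energy. He then reduces the nonlinear estimates to those of the flat equation, up to localized errors. We follow the same principle, with the Lax pair in place of the Galilean vector field. See \cite{Ch} for a potential with one eigenvalue and \cite{Po} for recent work on non-generic potentials.

Much less is known in the energy space. Cuccagna and Maeda \cite{CM} proved that small solutions converge locally to the orbit of a standing wave if $V$ is generic, decays exponentially and has one eigenvalue. Their result does not describe what escapes. Holmer, Marzuola and Zworski \cite{HMZ} showed that a fast soliton hitting a delta potential splits into solitons and radiation, on a logarithmic time interval. Decompositions of large solutions into a free wave and a weakly bound part are due to Tao \cite{Tao} and Liu and Soffer \cite{LS} in higher dimensions, and to Soffer and Stewart \cite{SS} for defocusing equations on the line; see also \cite{HJW}. In those works the radiation scatters linearly, which is false for \eqref{nls}.

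For $V=0$, the inverse scattering method \cite{ZS} gives soliton resolution for generic localized data \cite{BJM}. Even solutions with a delta potential are also integrable \cite{DP}. The long-time perturbation theory of \cite{DZ,CLT} concerns perturbations of the defocusing equation. We know of no earlier resolution theorem for general finite energy solutions of \eqref{nls} with a nonzero decaying potential.

\subsection{Main results}

To $q\in H^1$ one associates the Zakharov--Shabat function $a(\lambda;q)$, holomorphic in the upper half-plane $\C_+$. As we recall in Section~\ref{sec:zs},
\begin{equation}\label{form}
 a(\lambda;q)=\prod_j\frac{\lambda-z_j}{\lambda-\bar z_j}\,
 \exp\Big(\frac1{2i}\int_\R\frac{d\sigma(s)}{\lambda-s}\Big),
 \qquad \mu[q]:=\sigma+\sum_j4\Im z_j\,\delta_{z_j},
\end{equation}
where $\sigma=\sigma[q]$ is a positive measure on $\R$. The \emph{eigenvalues} $z_j\in\C_+$ are repeated according to multiplicity. The \emph{spectral measure} $\mu[q]$ has total mass $\|q\|_2^2$. For $z=\xi+i\eta$ we put
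\[
 v(z)=-4\xi,\qquad \Gamma_v=\{z\in\overline{\C}_+:v(z)=v\},\qquad
 Q_z(x)=2\eta e^{-2i\xi x}\operatorname{sech}(2\eta x).
\]
Thus $Q_z$ is the soliton with mass $4\eta$ and velocity $v(z)$.

\begin{defn}
A function $S\in H^1$ is a \emph{cluster of velocity $v$} if $\mu[S]$ is carried by $\Gamma_v$. It is a \emph{multisoliton} if $\sigma[S]=0$.
\end{defn}

A multisoliton with one eigenvalue $z$ equals $Q_z$ up to phase and translation. Those with finitely many eigenvalues are the classical $N$-solitons, and the others are uniform limits of these (Section~\ref{sec:darboux}). A cluster is a multisoliton unless $\mu[S]$ has an atom at the real endpoint of $\Gamma_v$.

\begin{thm}\label{thm:main}
Let $V$ satisfy \eqref{decay} and let $u_0\in H^1$. There is a finite measure $\mu_\infty=\sigma_\infty+\sum_j4\Im z_j\,\delta_{z_j}$ as in \eqref{form}, with $\mu_\infty(\Gamma_0)=0$, such that the following hold.
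\begin{enumerate}[(i)]
\item For every bounded continuous $g$ with $g(0)=0$,
\[
 \lim_{t\to\infty}\int g(x/t)|u(t,x)|^2\,dx=\int g(v(z))\,d\mu_\infty(z).
\]
\item Every sequence $t_n\to\infty$ has a subsequence along which
\begin{equation}\label{resolution}
 u(t_n)=U+\sum_{k\le K_n}S^k(\cdot-x_n^k)+r_n,\qquad \|r_n\|_{L^\infty}\to0.
\end{equation}
Here $U$ is the weak limit of $u(t_n)$, $K_n$ is nondecreasing, $|x_n^k|\to\infty$, and $|x_n^k-x_n^l|\to\infty$ for $k\ne l$. Each $S^k$ is a cluster of velocity $v^k=\lim x_n^k/t_n$. The eigenvalues of the clusters with $v^k\neq0$, taken together, are exactly the $z_j$. The remainder is bounded in $H^1$ and outgoing:
\begin{equation}\label{outgoing}
 \|g(x/t_n)r_n-g(-2i\partial_x)r_n\|_{L^2}\to0\qquad\text{for } g\in C_c(\R).
\end{equation}
\item There is a set $\cG$ with $T^{-1}|\cG\cap[0,T]|\to1$ such that, if $t_n\in\cG$, every $S^k$ with $v^k\ne0$ is a multisoliton and, for $g$ as in (i),
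\[
 \int g(2k)|\hat r_n(k)|^2\,dk\to\int g(v(z))\,d\sigma_\infty(z).
\]
If $\sigma_\infty$ has no atoms, one can take $\cG=[0,\infty)$.
\item If the velocities $v(z_j)$ are distinct, there are real $\theta_j(t)$ and $x_j(t)=v(z_j)t+o(t)$ such that, for every $\delta>0$,
\[
 \Big\|u(t)-\sum_je^{i\theta_j(t)}Q_{z_j}(\cdot-x_j(t))\Big\|_{L^\infty(|x|\ge\delta t)}\to0
 \qquad\text{as } t\to\infty \text{ in }\cG.
\]
\end{enumerate}
\end{thm}

For small mass we can identify the trapped state $U$ and control the zero-velocity part as well. We consider two classes of potentials.
\begin{itemize}
\item[(R)] Either $V=\gamma\delta_0$ with $\gamma>0$, or $V$ is Lipschitz, tends to zero, and satisfies $xV'\le0$ and $|V'|\simeq|x|^{-1-\alpha}$ for large $|x|$, with $\alpha>0$.
\item[(G)] $V\in C^1$, $V$ and $V'$ decay exponentially, $Hf=0$ has no bounded solution $f\ne0$, and $H$ has at most one eigenvalue.
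\end{itemize}
If $H$ has an eigenvalue, $\mathcal Q[\beta]$, $\beta\in\C$, denotes the family of small standing waves bifurcating from it (Section~\ref{sec:small}). Otherwise we set $\mathcal Q=0$ and $\beta=0$.

\begin{thm}\label{thm:small}
Let $V$ satisfy (R) or (G). There is $m_0>0$ such that every solution with $u_0\in H^1$ and $\|u_0\|_2^2\le m_0$ can be written as $u(t)=\mathcal Q[\beta(t)]+q(t)$, where $|\beta(t)|$ has a limit $\beta_\infty$ and $q(t)\to0$ locally uniformly. The measures $\mu[q(t)]$ converge weakly to an extension of $\mu_\infty$ to all of $\overline\C_+$, of total mass $\|u_0\|_2^2-\|\mathcal Q[\beta_\infty]\|_2^2$.

For the extended measure, (ii) and (iii) hold with $U=e^{i\theta}\mathcal Q[\beta_\infty]$ and without the restrictions $v^k\ne0$ and $g(0)=0$. If its eigenvalues have distinct velocities, then
\[
 \Big\|u(t)-\mathcal Q[\beta(t)]-\sum_je^{i\theta_j(t)}Q_{z_j}(\cdot-x_j(t))\Big\|_{L^\infty(\R)}\to0
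 \qquad\text{as } t\to\infty\text{ in }\cG.
\]
\end{thm}

\begin{rmk}[What is not proved]
For large data we do not classify $U$, and we do not prove that the spectra of the zero-velocity clusters converge. We also do not know whether the exceptional times in (iii) can occur. At such times an atom of $\sigma_\infty$ would refocus into a cluster. The model for this is the square integrable rogue wave of infinite order \cite{BLM,BM}.
\end{rmk}

\begin{rmk}[The radiation]
We describe the radiation through its Fourier modulus and \eqref{outgoing}. A fixed profile with a logarithmic phase should not be expected for general $H^1$ data, since this already fails for the flat defocusing equation \cite{XC}.
\end{rmk}

\begin{rmk}[Fast solitons]
After rescaling, the regime of \cite{HMZ} is that of small mass and a fixed repulsive delta potential. Theorem~\ref{thm:small} therefore describes those solutions as $t\to\infty$.
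\end{rmk}

\subsection{Sketch of the argument}

\subsubsection{Transport of the spectrum}
Let $a_{t,y}=a(\cdot\,;u(t)\one_{x>y})$. Along a line of slope $\nu$ in spacetime, the Hermitian part of the Lax connection is
\[
 2\Im\lambda\begin{pmatrix}\nu-v(\lambda)&iu\\-i\bar u&0\end{pmatrix}.
\]
It contains no derivative of $u$, and $\int|u|^2\,dt$ is bounded on a typical line. For $v(\lambda)>\nu$ this gives $a_{t',y'}\approx\cA\,a_{t,y}$, with $\cA$ holomorphic and $\log|\cA|\lesssim\Im\lambda$. Such a factor can only add spectrum. So spectrum that is faster than the line stays to its right.

The potential produces an additive error $O(y^{-\alpha})$. This is delicate, because $a$ may be as small as $e^{-C/\Im\lambda}$. We show that it costs $(\log y)^{-3/2}$ in the measure, which is summable over dyadic scales. The resulting estimate plays the role of the propagation estimates of linear scattering theory \cite{DG}, and yields (i) and (ii).

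\subsubsection{Dispersion of the real spectrum}
Far from the origin, $u$ is close to a flat solution for a long time. We remove the large eigenvalues of that solution by Darboux transformations. For what remains, the trace formulas make the interaction Morawetz functional almost monotone, although the equation is focusing. This yields (iii).

\subsubsection{Small mass}
Here local decay makes the time derivative of $a(\lambda;q(t))$ integrable, so the whole spectral measure converges.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects the spectral theory. The three steps above are carried out in Sections~\ref{sec:prop}, \ref{sec:disp} and~\ref{sec:small}. The theorems are proved in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and standard facts}
We write $\lambda=\xi+i\eta$, use the unitary Fourier transform, and set
\[
 M(q)=\|q\|_2^2,\qquad P(q)=\Im\int\bar qq',\qquad E(q)=\|q'\|_2^2-\|q\|_4^4.
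\]
Since
\begin{equation}\label{amalgam}
 \sum_{j\in\mathbb Z}\sup_{[j,j+1]}|q|^2\lesssim\|q\|_2\|q\|_{H^1},
\end{equation}
$H$ has form domain $H^1$. By the standard theory \cite{Caz}, \eqref{nls} has a unique solution $u\in C(\R;H^1)$. It conserves mass and is bounded in $H^1$. Outside Section~\ref{sec:small}, constants may depend on this bound. The local conservation of mass gives
\begin{equation}\label{speed}
 \int_{|x|>R}|u(t)|^2\le\int_{|x|>R/2}|u_0|^2+C|t|/R.
\end{equation}

A \emph{local limit} is a locally uniform limit. On bounded subsets of $H^1$, local convergence is precompact and is metrized by $\mathrm d(f,g)=\sup_xe^{-|x|}|f-g|$. A point $y$ is \emph{$L$-quiet} for $q$ if
\[
 \int_{|x-y|\le L^{1/4}}|q|^2\le L^{-1/2}.
\]
By Chebyshev's inequality, the remaining points have measure at most $2M(q)L^{3/4}$. We say that $y$ is \emph{quiet at time $t$} if it is $|y|$-quiet for $u(t)$. If $|y|$ is large, there are quiet points within $O(|y|^{3/4})$ on both sides of $y$.

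A \emph{flat solution} is an $H^1$ solution of \eqref{nls} with $V=0$. We denote the flat flow by $\Phi_t$.

\begin{lemma}\label{lem:far}
For each $T$, $\displaystyle\lim_{R\to\infty}\sup_{s\ge0}\sup_{0\le t\le T}\|u(s+t)-\Phi_tu(s)\|_{L^\infty(|x|\ge R)}=0$.
\end{lemma}
\begin{proof}
Take any $s_n$ and $|y_n|\to\infty$. The translates by $y_n$ of $u(s_n+t)$ and $\Phi_tu(s_n)$ are bounded in $L^\infty_tH^1\cap W^{1,\infty}_tH^{-1}$, so subsequences converge locally uniformly in $(t,x)$. By \eqref{decay}, both limits solve the flat equation, with the same data. An $L^2$ Gronwall estimate shows that they coincide.
\end{proof}

\subsection{Spectral theory for the Zakharov--Shabat system}\label{sec:zs}
This material is essentially known; see \cite{ZS,KT1}. We prove it in the form that we need. For $\eta>0$ consider
\begin{equation}\label{zs}
 \psi'=\sU\psi,\qquad \sU=\begin{pmatrix}-2i\lambda&q\\-\bar q&0\end{pmatrix},
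\end{equation}
and put $q_\eta=e^{-2\eta|\cdot|}*|q|$. Let $\sS(x,y)$ be the matrix taking $\psi(y)$ to $\psi(x)$. The identity $(|\psi|^2)'=4\eta|\psi_1|^2$ and Duhamel's formula give, for $x\le y$,
\begin{equation}\label{S}
 \|\sS(x,y)\|\le1,\qquad
 |\sS(x,y)e_1|\le e^{-2\eta(y-x)}+\int_x^ye^{-2\eta(y-s)}|q(s)|\,ds.
\end{equation}
For compactly supported $q$, the \emph{Jost solution} $\psi$ is the solution equal to $e_2$ near $+\infty$. It satisfies
\begin{equation}\label{psi}
 |\psi|\le1,\qquad|\psi_1(y)|\le\int_y^\infty e^{-2\eta(s-y)}|q(s)|\,ds.
\end{equation}
We define $a(\lambda;q)=\psi_2(-\infty)$, so that $\psi_2(y)=a(\lambda;q\one_{x>y})$. By \eqref{S}, \eqref{psi} and Duhamel's formula,
\begin{equation}\label{lip}
 \|\psi[q]-\psi[\tilde q]\|_\infty\lesssim\big(\eta^{-1/2}+\eta^{-1}(\|q\|_2+\|\tilde q\|_2)\big)\|q-\tilde q\|_2.
\end{equation}
All of this therefore extends to $q\in L^2$, and $\psi$ is the only solution tending to $e_2$ at $+\infty$. The function $a$ is holomorphic and $|a|\le1$. From $\psi(x)=\sS(x,y)\psi(y)$ we obtain the cutting formula
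\begin{equation}\label{cut}
 |a(\lambda;q)-a(\lambda;q\one_{x<y})\,a(\lambda;q\one_{x>y})|\le q_\eta(y).
\end{equation}
The Picard series shows that $a(\lambda;q(-\,\cdot))=\overline{a(-\bar\lambda;q)}$, so reflection in $x$ reverses $v(z)$.

\begin{lemma}\label{lem:trace}
If $q\in L^2\cap L^\infty$, then \eqref{form} holds and $\mu=\mu[q]$ has mass $M(q)$. If $q\in H^1$, then
\begin{equation}\label{trace}
 P(q)=-2\int\Re z\,d\mu,\qquad E(q)=4\int\big((\Re z)^2-\tfrac13(\Im z)^2\big)\,d\mu.
\end{equation}
\end{lemma}
\begin{proof}
The operator $G=(\partial_x+2i\lambda)^{-1}$ has norm at most $1/(2\eta)$ on every $L^p$. For $\eta\ge2\|q\|_\infty$, the equation $m=G(q+\bar qm^2)$ is solved by contraction in $\{\|m\|_\infty\le1/2\}$, and $\|m\|_p\le\|q\|_p/\eta$. Then $\psi=(m,1)\exp\int_x^\infty\bar qm$, and so
\begin{equation}\label{linear}
 \log a=\int\bar qm=\int\frac{|\hat q(k)|^2}{i(k+2\lambda)}\,dk+O(\eta^{-3}\|q\|_4^4).
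\end{equation}
In particular $a$ has no zeros there, and $\log a(i\kappa)\sim-M(q)/(2\kappa)$ as $\kappa\to\infty$. The canonical factorization of bounded holomorphic functions gives a positive measure $\mu$ of the stated form such that, for large $\kappa$,
\[
 -\log|a(i\kappa)|=\frac14\int\!\!\int_{-1}^1\frac{\kappa+s\Im z}{(\kappa+s\Im z)^2+(\Re z)^2}\,ds\,d\mu(z).
\]
Fatou's lemma and dominated convergence show that $\mu$ has mass $M(q)$. This proves \eqref{form}, which for large $\eta$ reads
\begin{equation}\label{cauchy}
 \log a(\lambda)=\frac1{4i}\int\!\!\int_{-1}^1\frac{ds\,d\mu(z)}{\lambda-\Re z-is\Im z}.
\end{equation}
If $q\in H^1$ and $\lambda=i\kappa$, we have $-2\kappa m\to q$ in $L^4$, and hence
\[
 \log a(i\kappa)=-\frac{M}{2\kappa}-\frac{iP}{4\kappa^2}+\frac{E}{8\kappa^3}+o(\kappa^{-3}).
\]
Fatou's lemma, applied to the real part, gives $\int(\Re z)^2d\mu<\infty$. Expanding \eqref{cauchy} then gives \eqref{trace}.
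\end{proof}

Eigenvalues satisfy $\Im z\le M(q)/4$. By \eqref{trace} and the Gagliardo--Nirenberg inequality, a subset of $H^1$ is bounded if and only if $\int\jb z^2d\mu[q]$ is bounded on it.

A \emph{test function} is a nonnegative $f\in C_c^\infty(\C)$ that is even in $\eta$. It satisfies $|\Delta(\eta f)|\lesssim|\eta|$. Since $\log|a|$ is a superposition of Green functions and Poisson kernels,
\begin{equation}\label{green}
 \mu[q](f)=\frac2\pi\iint_{\C_+}\log|a(\lambda;q)|\,\Delta(\eta f)\,d\xi\,d\eta.
\end{equation}

Limits of measures will be vague limits on $\overline\C_+$. Let $q_n$ be bounded in $L^2\cap L^\infty$. Every limit point of $\mu[q_n]$ again has the form \eqref{form}. By \eqref{cauchy}, Vitali's theorem and \eqref{green}, convergence of $\mu[q_n]$ is equivalent to pointwise convergence of $a(\cdot\,;q_n)$. Products of functions $a$ correspond to sums of measures. By \eqref{lip}, changing $q_n$ by $o(1)$ in $L^2$ does not affect the limit. If such a change makes $q_n$ bounded in $H^1$, the measures are tight, and the total masses converge as well.

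\begin{lemma}\label{lem:dec}
Let $q_n$ be bounded in $L^2\cap L^\infty$, with $\mu[q_n]\to\mu_*$.
\begin{enumerate}[(a)]
\item If $q_n(\cdot+x_n)\to w$ locally, then $\mu[q_n-w(\cdot-x_n)]\to\mu_*-\mu[w]$. In particular, $\mu[w]\le\mu_*$.
\item If $\|q_n\|_\infty\to0$, then $\mu_*$ is carried by $\R$ and is the limit of the images of $|\hat q_n(k)|^2dk$ under $k\mapsto-k/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (b) follows from \eqref{linear}. For (a), take $x_n=0$ and apply \eqref{cut} at $\pm R$. Put $b_n=a(q_n\one_{x<-R})a(q_n\one_{x>R})$. By \eqref{lip}, both $a(q_n)-a(w)b_n$ and $a(q_n-w)-b_n$ tend to zero as $n\to\infty$ and then $R\to\infty$.
\end{proof}

\subsection{Darboux transformations}\label{sec:darboux}
These transformations are classical; see \cite{MS,KT2}.

\begin{lemma}\label{lem:darboux}
Let $q\in H^1$ and $z\in\C_+$, and let $\phi\ne0$ solve \eqref{zs} at $\lambda=z$. Put $\Pi=\phi\phi^*/|\phi|^2$ and $\tilde q=q+4\Im z\,\Pi_{12}$. Then $\tilde q\in H^1$, $\sigma[\tilde q]=\sigma[q]$, and for every interval $I$
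\begin{equation}\label{dmass}
 \|\tilde q-q\|_\infty\le2\Im z,\qquad\Big|\int_I(|\tilde q|^2-|q|^2)\Big|\le4\Im z.
\end{equation}
If $z$ is an eigenvalue and $\phi$ is the Jost solution, then $\mu[\tilde q]=\mu[q]-4\Im z\,\delta_z$. This operation, the \emph{removal} of $z$, takes flat solutions to flat solutions.
\end{lemma}
\begin{proof}
Differentiation gives $|\tilde q|^2-|q|^2=4\Im z\,\Pi_{11}'$ and $|\Pi_{12}'|\lesssim|z||\Pi_{12}|+|q|$. This proves \eqref{dmass} and shows that $\Pi_{12}\in H^1$. Since $|\Pi_{12}|^2=\Pi_{11}(1-\Pi_{11})$, the entry $\Pi_{11}$ tends to $0$ or $1$ at each end.

Let $\mathsf T=\lambda-z\Pi-\bar z(1-\Pi)$. By the definition of $\tilde q$, the matrix $\mathsf T'+\mathsf T\sU-\tilde\sU\mathsf T$ is independent of $\lambda$. It annihilates $\phi$ at $\lambda=z$ and $(-\bar\phi_2,\bar\phi_1)$ at $\lambda=\bar z$, so it vanishes. Hence $\mathsf T\psi/\mathsf T_{22}(+\infty)$ is the Jost solution of $\tilde q$, and
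\[
 a(\lambda;\tilde q)=a(\lambda;q)\,\mathsf T_{22}(-\infty)/\mathsf T_{22}(+\infty).
\]
Here $\mathsf T_{22}$ equals $\lambda-z$ if $\Pi_{11}=0$ and $\lambda-\bar z$ if $\Pi_{11}=1$. Thus $\sigma$ is unchanged.

In a removal, $\Pi_{11}(+\infty)=0$. Also $\phi(-\infty)=0$ and $(\log|\phi|^2)'=4\Im z\,\Pi_{11}$, so $\Pi_{11}$ is not integrable near $-\infty$. As $\Pi_{12}\in L^2$, this forces $\Pi_{11}(-\infty)=1$, which gives the formula for $\mu[\tilde q]$.

For a Schwartz flat solution, $a$ is conserved and the Jost solution solves both Lax equations. Hence $\tilde q$ is a flat solution by Darboux's theorem, whether or not $z$ is an eigenvalue. The $H^1$ case follows by approximation, using \eqref{lip}, the $H^1$ bound given by \eqref{trace}, and uniqueness in $L^\infty_tH^1$.
\end{proof}

The transformation is inverted by replacing $\Pi$ with $1-\Pi$. Multisolitons with finitely many eigenvalues are therefore the iterated Darboux transforms of zero, that is, the classical ones. From a general multisoliton, remove $z_{N+1},z_{N+2},\dots$ in turn. By \eqref{dmass}, the results converge in $L^2\cap L^\infty$ to an $N$-soliton at uniform distance at most $2\sum_{j>N}\Im z_j$.

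\begin{lemma}\label{lem:pure}
Let $q_n$ be bounded in $H^1$, with local limit $w$. Let $q_n^j$ be obtained from $q_n$ by removing eigenvalues $z_{n,1},\dots,z_{n,j}$ in turn, for $j\le J_n$. Suppose that $q_n^{J_n}\to0$ in $L^2_{\rm loc}$ and that
\begin{equation}\label{tails}
 \lim_{J\to\infty}\limsup_{n\to\infty}\sum_{J<j\le J_n}\Im z_{n,j}=0.
\end{equation}
Then $w$ is a multisoliton.
\end{lemma}
\begin{proof}
Put $q_n^j=q_n^{J_n}$ for $j>J_n$. All these functions are bounded in $H^1$, since removal decreases $\mu$. Along a subsequence, $q_n^j\to w^j$ locally for every $j$.

If the $j$th step is absent or $\Im z_{n,j}\to0$, then $w^j=w^{j-1}$. Otherwise we may assume, by \eqref{trace}, that $z_{n,j}$ converges in $\C_+$. We may also assume that the solutions $\phi$, normalized by $|\phi(0)|=1$, converge. Then $w^j$ is a Darboux transform of $w^{j-1}$. In either case $\sigma[w^j]=\sigma[w^{j-1}]$. By \eqref{dmass},
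\[
 \sigma[w](\R)=\sigma[w^J](\R)\le M(w^J)\le4\limsup_{n\to\infty}\sum_{J<j\le J_n}\Im z_{n,j}.
\]
Now let $J\to\infty$.
\end{proof}

\section{Propagation estimates}\label{sec:prop}

\subsection{Statement of results}
Write $\mu_{t,y}=\mu[u(t)\one_{x>y}]$. The basic estimate is the following.

\begin{prop}\label{prop:step}
Fix $\nu\in\R$, $K\ge2$ and a test function $f$. Let $y>0$ be large and quiet at time $t$. Suppose that $(v(z)-\nu)(t'-t)>0$ on $\supp f$ and that
\[
 |t'-t|\le Ky,\qquad \max(y',y/K)\le y+\nu(t'-t)-y/K.
\]
Then $\mu_{t',y'}(f)\ge\mu_{t,y}(f)-C(\log y)^{-3/2}$, with $C$ independent of $t,t',y,y'$.
\end{prop}

It implies that the spectrum to the right of the potential converges and is sorted by velocity.

\begin{prop}\label{prop:limit}
There is a finite measure $\mu^+$ of the form \eqref{form}, carried by $\{v(z)>0\}$, with the following property. Let $t_n,y_n\to\infty$, with $y_n$ quiet at time $t_n$ and $y_n/t_n\to v\in[0,\infty)$. Then every limit point of $\mu_{t_n,y_n}$ equals $\mu^+$ on $\{v(z)>v\}$ and vanishes on $\{v(z)<v\}$. If $v>0$, it is at most $\mu^+$ on $\Gamma_v$.
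\end{prop}

\subsection{Convergence of the spectrum}
We first deduce Proposition~\ref{prop:limit} from Proposition~\ref{prop:step}.

\begin{proof}[Proof of Proposition~\ref{prop:limit}]
\emph{Step 1: iteration.} Let $0<v'<\nu$ and let $f$ be supported in $\{\pm v(z)>\nu\}$. We claim that
\begin{equation}\label{chain}
 \mu_{t',y'}(f)\ge\mu_{t,y}(f)-C(\log y)^{-1/2}
\end{equation}
if $y$ is large and quiet at time $t$, $\pm(t'-t)\ge y/v'$, and $y'\le y+v'|t'-t|$.

Choose times $t=s_0,s_1,\dots,s_N=t'$ so that consecutive values of $Y_k=y+v'|s_k-t|$ have ratio in $[2,4]$. Let $b_0=y$ and $b_N=y'$. For $0<k<N$, let $b_k=Y_k+O(Y_k^{3/4})$ be quiet at time $s_k$. Then
\[
 b_k+\nu|s_{k+1}-s_k|-Y_{k+1}\ge(\nu/v'-1)Y_k-O(Y_k^{3/4}).
\]
So Proposition~\ref{prop:step} applies from $(s_k,b_k)$ to $(s_{k+1},b_{k+1})$, with slope $\pm\nu$ and a fixed $K$. Summing the errors $C(\log(2^ky))^{-3/2}$ proves \eqref{chain}.

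\emph{Step 2: fast spectrum.} For $f$ supported in $\{v(z)>0\}$, let $\mu^+(f)$ be the limit superior of $\mu_{t,y}(f)$ as $t,y\to\infty$ with $y$ quiet at time $t$. Suppose that $f$ is supported in $\{v(z)>\nu\}$ and $v<v'<\nu$. For fixed $(t,y)$ and large $n$, \eqref{chain} applies with $(t',y')=(t_n,y_n)$. Hence $\liminf\mu_{t_n,y_n}(f)\ge\mu^+(f)$, and so $\mu_{t_n,y_n}(f)\to\mu^+(f)$. Taking a sequence with $v=0$ shows that $\mu^+$ is a measure of the required form.

\emph{Step 3: slow spectrum.} If $v=0$ and $f$ is supported in $\{v(z)<0\}$, we use \eqref{chain} backward in time:
\[
 \mu_{t_n,y_n}(f)\le\mu_{0,y_n}(f)+o(1)=o(1).
\]
Now let $v>0$ and let $f$ be supported in $\{v(z)<\nu\}$, where $0<\nu<v$. Apply Proposition~\ref{prop:step} with $t'=t_n/J$, $J\ge2$, and $y'=(v-\nu)t_n/2$. By \eqref{speed},
\[
 \mu_{t_n,y_n}(f)\le\|f\|_\infty\int_{x>y'}|u(t_n/J)|^2+o(1)\le C/J+o(1),
\]
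with $C$ independent of $J$. Let $J\to\infty$.

For the last assertion, choose quiet points $y_n'\sim y_n/2$. By \eqref{cut} at $y_n$, each limit point of $\mu_{t_n,y_n}$ is bounded by a limit point of $\mu_{t_n,y_n'}$. The latter equals $\mu^+$ on $\Gamma_v$.
\end{proof}

\subsection{Transport of the Jost solution}
We next estimate the failure of the Lax equation. The underlying computation is the one used in soliton perturbation theory \cite{KN}. We allow a forcing term, for use in Section~\ref{sec:small}.

\begin{lemma}\label{lem:transport}
Let $I$ be the interval with endpoints $t,t'$. Let $q\in C(I;H^1)$ solve $iq_t+q_{xx}+2|q|^2q=Vq+F$ with $F\in C(I;L^2)$, and put
\[
 d\mathcal F=|q|\,d|V_1|+(|F|+|V_2'|q_\eta)\,dx.
\]
\begin{enumerate}[(a)]
\item $|a(\lambda;q(t'))-a(\lambda;q(t))|\le\int_I\int_\R q_\eta\,d\mathcal F\,ds$.
\item Let $\ell$ be affine with slope $\nu$, with $\ell(t)\le y$ and $y'\le\ell(t')$. Put
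\[
 N=\int_I|q(s,\ell(s))|^2ds,\qquad W=\exp\Big(\frac{2\eta N}{|v(\lambda)-\nu|}\Big).
\]
On $\{\lambda\in\C_+:(v(\lambda)-\nu)(t'-t)>0\}$ there is a holomorphic $\cA$ with $|\cA|\le W$ and
\begin{multline*}
 |a(\lambda;q(t')\one_{x>y'})-\cA(\lambda)\,a(\lambda;q(t)\one_{x>y})|\\
 \le W\Big(q_\eta(t,y)+\int_I\int_{x\ge\ell(s)}\big(e^{-2\eta(x-\ell(s))}+q_\eta\big)\,d\mathcal F\,ds\Big).
\end{multline*}
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose first that $q$ is $C^1$ in time with values in $C_c^\infty$, and that $V_1=0$. Set
\[
 \sB=\begin{pmatrix}-4i\lambda^2+i|q|^2-iV_2&2\lambda q+iq_x\\-2\lambda\bar q+i\bar q_x&-i|q|^2\end{pmatrix}.
\]
A direct calculation gives
\[
 \sU_t-\sB_x+[\sU,\sB]=\mathsf F:=\begin{pmatrix}iV_2'&-iF\\-i\bar F&0\end{pmatrix}.
\]
The defect $e=\psi_t-\sB\psi$ thus solves $e_x=\sU e+\mathsf F\psi$, and it vanishes near $+\infty$. The two components of $\mathsf F\psi$ are bounded by $|F|+|V_2'|q_\eta$ and $|F||\psi_1|$. By \eqref{S} and \eqref{psi},
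\begin{equation}\label{defect}
 |e(s,b)|\le\int_{x\ge b}\big(e^{-2\eta(x-b)}+q_\eta\big)\,d\mathcal F.
\end{equation}
To the left of the support of $q$, the second component of $e$ is $\partial_ta$. Letting $b\to-\infty$ proves (a).

Along $\ell$ we have $\frac d{ds}\psi=(\sB+\nu\sU)\psi+e$. With $\gamma=v(\lambda)-\nu$, the Hermitian part of $\sB+\nu\sU$ is
\[
 2\eta\begin{pmatrix}-\gamma&iq\\-i\bar q&0\end{pmatrix}.
\]
Multiplied by the sign of $\gamma$, this matrix is at most $2\eta|q|^2/|\gamma|$. The propagator $\mathcal T(t',s)$ of $\sB+\nu\sU$ therefore has norm at most $W$ for $s\in I$. We have
\[
 \psi(t',y')=\sS_{t'}(y',\ell(t'))\Big(\mathcal T(t',t)\sS_t(\ell(t),y)\psi(t,y)+\int_t^{t'}\mathcal T(t',s)e(s,\ell(s))\,ds\Big).
\]
Let $\cA$ be the $(2,2)$ entry of $\sS_{t'}\mathcal T(t',t)\sS_t$. Then (b) follows from \eqref{defect} and $|\psi_1(t,y)|\le q_\eta(t,y)$.

In general, apply this to $q_n=\chi(x/n)(\varrho_n*q)$, where $\chi$ is a cutoff and $\varrho_n\ge0$ is a mollifier in $x$. It solves the equation with potential $V_2$ and forcing $\chi(x/n)\varrho_n*(V_1q+F)+o(1)$, the error being measured in $C(I;L^2)$. The bounds involve no derivative of $q_n$. They pass to the limit by \eqref{amalgam} and \eqref{lip}, and a subsequence of the $\cA_n$ converges by Montel's theorem.
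\end{proof}

\subsection{From holomorphic functions to measures}

\begin{lemma}\label{lem:compare}
Let $\Omega=\{\eta>0,\ \pm(\xi-\xi_0)>0\}$, and let $\Sigma$ be a compact rectangle in $\{\eta\ge0,\ \pm(\xi-\xi_0)>0\}$. Fix $\lambda_0\in\Sigma\cap\Omega$, $C_0\ge0$, and a test function $f$ with $\supp f\cap\overline\C_+\subset\Sigma$.

Let $a=a(\cdot\,;q)$ and $\tilde a=a(\cdot\,;\tilde q)$, with $q,\tilde q\in L^2\cap L^\infty$ and $|\tilde a(\lambda_0)|\ge1/2$. Suppose that $\cA$ is holomorphic in $\Omega$ and that, for some large $L$,
\[
 |\cA|\le e^{C_0\eta}\ \text{ in }\Omega,\qquad|\tilde a-\cA a|\le e^{-2L}\ \text{ in }\Sigma\cap\{\eta\ge L^{-2}\}.
\]
Then $\mu[\tilde q](f)\ge\mu[q](f)-CL^{-3/2}$.
\end{lemma}
\begin{proof}
We first show that if $h$ is holomorphic in $\Omega$, $|h|\le1$ and $h(\lambda_0)\ne0$, then
\begin{equation}\label{schur}
 \iint_\Sigma\log|h|\,\Delta(\eta f)\ge0,\qquad
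 \iint_\Sigma\eta\,\big|\log|h|\big|^{5/2}\lesssim\big|\log|h(\lambda_0)|\big|^{5/2}.
\end{equation}
The map $\pm(\lambda-\xi_0)^2$ takes $\Omega$ onto $\C_+$. It is a diffeomorphism near $\Sigma$, with imaginary part comparable to $\eta$. We may therefore work in $\C_+$, with $\eta f$ replaced by a smooth compactly supported $g\ge0$ that vanishes on $\R$.

Let $G(\lambda,z)=\log|(\lambda-\bar z)/(\lambda-z)|$. By the canonical factorization, $-\log|h|$ is a superposition of the kernels $G(\cdot,z)/G(\lambda_0,z)$ and their limits as $z\to\R\cup\{\infty\}$, with total weight $-\log|h(\lambda_0)|$. The first inequality follows from $-\iint G(\cdot,z)\Delta g=2\pi g(z)$.

For the second, note that the kernels are uniformly bounded on $\Sigma$ when $|z|$ is large. For bounded $z$ we have $G(\lambda_0,z)\gtrsim\Im z$ and
\[
 \frac{G(\lambda,z)}{\Im z}\lesssim\frac1{|\lambda-\bar z|}\Big(1+\log\frac{|\lambda-\bar z|}{|\lambda-z|}\Big).
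\]
Since $\eta\le|\lambda-\bar z|$, it follows that $\eta\,(G(\lambda,z)/G(\lambda_0,z))^{5/2}\lesssim|\lambda-z|^{-3/2}$. This is integrable on $\Sigma$, uniformly in $z$. Minkowski's inequality completes the proof of \eqref{schur}.

Apply the first inequality to $h=\cA e^{iC_0\lambda}$. Since $\iint\eta\,\Delta(\eta f)=0$, formula \eqref{green} gives
\[
 \mu[\tilde q](f)-\mu[q](f)\ge-C\iint_\Sigma\eta\,\big|\log|\tilde a|-\log|\cA a|\big|.
\]
Apply the second inequality to $\tilde a$ and to $\cA ae^{iC_0\lambda}$, both of which are bounded below at $\lambda_0$. It shows that replacing each logarithm by $\max(\log|\cdot|,-L)$ changes the integral by $O(L^{-3/2})$. The truncated logarithm has Lipschitz constant $e^L$. So the region $\eta\ge L^{-2}$ contributes $O(e^{-L})$, and the region $\eta<L^{-2}$ contributes $O(L^{-3})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
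Consider the lines $\ell(s)=y-b+\nu(s-t)$ with $0\le b\le y/K$. They satisfy the endpoint conditions of Lemma~\ref{lem:transport}(b), and $\ell\ge y/K$ on $I$. The average of $N$ over $b$ is at most $K^2M(u_0)$. Fix a line for which $N$ obeys this bound.

Choose a quadrant $\Omega$ on which $|v(\lambda)-\nu|$ is bounded below, and a rectangle $\Sigma$ as in Lemma~\ref{lem:compare}. By \eqref{linear}, we can take $\Sigma$ tall enough to contain a suitable $\lambda_0$. Then $W\le e^{C_0\eta}$ in $\Omega$. On $\Sigma$, quietness gives
\[
 u_\eta(t,y)\lesssim\eta^{-1/2}\big(y^{-1/4}+e^{-2\eta y^{1/4}}\big).
\]
By \eqref{decay} and \eqref{amalgam}, the double integral in Lemma~\ref{lem:transport}(b) is $O(|I|\,y^{-1-\alpha}\eta^{-2})=O(y^{-\alpha}\eta^{-2})$. Hence Lemma~\ref{lem:compare} applies, for large $y$, with $L=\frac14\min(\alpha,\frac14)\log y$.
\end{proof}

\section{Dispersion of the real spectrum}\label{sec:disp}

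In this section we prove that, at most times, the distant local limits of $u$ are multisolitons.

\begin{prop}\label{prop:density}
Let $\mathcal B\subset[0,\infty)$ be measurable with positive upper density, and let $\tau:\mathbb N\to\R$ be arbitrary. There are integers $R_n\to\infty$ and times $t_n\to\infty$ in $\mathcal B$, with $t_n\ge\tau(R_n)$, such that every subsequential local limit of $u(t_n,\cdot+y_n)$ with $|y_n|\ge R_n$ is a multisoliton.
\end{prop}

The proof uses the interaction Morawetz identity \cite{CGT,PV}, localized as in \cite{DM}. Here its positivity comes from the trace formulas.

\begin{lemma}\label{lem:morawetz}
Let $w_n$ be flat solutions, bounded in $L^\infty_tH^1$, whose eigenvalues satisfy $\sup\Im z\to0$ as $n\to\infty$. Then $n^{-1}\int_0^n\|w_n(t)\|_\infty^{10}\,dt\to0$.
\end{lemma}
\begin{proof}
Write $w=w_n$, $\rho=|w|^2$, $p=\Im(\bar ww_x)$ and $R=n^{1/2}$. Let $\varphi$ be odd, with $\varphi'=(1-|x|/R)_+$, and set
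\[
 \mathcal I=\iint\varphi(x-y)p(x)\rho(y)\,dx\,dy=O(R).
\]
Let $M_s,P_s,E_s,N_s$ be the integrals over $I_s=[s,s+R]$ of $\rho$, $p$, $|w_x|^2-\rho^2$ and $\rho^2$. We have
\[
 \rho_t+2p_x=0,\qquad p_t+\partial_x(2|w_x|^2-\rho^2-\tfrac12\rho_{xx})=0,
\]
and $\varphi'(x-y)=R^{-1}\int\one_{I_s}(x)\one_{I_s}(y)\,ds$. The term $\rho_{xx}$ contributes $(2R)^{-1}\int(\int_{I_s}\rho_x)^2ds\ge0$ to $\mathcal I'$. Therefore
\begin{equation}\label{mor}
 \mathcal I'\ge\frac2R\int(M_sE_s-P_s^2)\,ds+\frac1R\int M_sN_s\,ds.
\end{equation}
By the $H^1$ bound, $|w|\ge\|w\|_\infty/2$ on an interval of length $c\|w\|_\infty^2$. So the last term is at least $c\|w\|_\infty^{10}$. It remains to show that the first term is at least $-o(1)$, uniformly in $t$.

Call $s$ good if $s$ and $s+R$ are $R$-quiet for $w(t)$. The other $s$ have measure $O(R^{3/4})$ and contribute $o(1)$. Take any times $t_n$ and good points $s_n$. Multiply $w_n(t_n)$ by a smooth cutoff that is supported in $I_{s_n}$ and equals $1$ on $[s_n+1,s_n+R-1]$, and call the result $g_n$. By quietness,
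\[
 M(g_n)=M_{s_n}+o(1),\quad P(g_n)=P_{s_n}+o(1),\quad E(g_n)\le E_{s_n}+o(1).
\]
By \eqref{cut} and \eqref{lip}, each limit point of $\mu[g_n]$ is bounded by a limit point of $\mu[w_n]$, and so is carried by $\R$. These measures are tight, so $\int(\Im z)^2d\mu[g_n]\to0$. The trace formulas and the Cauchy--Schwarz inequality give
\[
 M(g_n)E(g_n)-P(g_n)^2\ge-\frac43M(g_n)\int(\Im z)^2d\mu[g_n]=-o(1).
\]
Thus $M_sE_s-P_s^2\ge-\epsilon_n$ for all $t$ and all good $s$, where $\epsilon_n\to0$. We also have $M_sE_s-P_s^2\ge-M_sN_s\ge-CM_s^2$. Together these give the lower bound $-C\epsilon_n^{1/2}M_s$. This suffices, because $R^{-1}\int M_s\,ds=M(w)$. Integrating \eqref{mor} over $[0,n]$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:density}]
By Lemma~\ref{lem:far}, choose $R_n\ge n$ so that the flat flow approximates $u$ to within $1/n$ on $|x|\ge R_n/2$, for a time $n$. There are $c>0$ and $s_n\ge\max(n,\tau(R_n))$ with $|\mathcal B\cap[s_n,s_n+n]|\ge cn$. Put $w_n(t)=\Phi_tu(s_n)$.

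List the imaginary parts of the eigenvalues of $w_n$ as $\eta_{n,1}\ge\eta_{n,2}\ge\cdots$, completing the list by zeros if necessary. Along a subsequence, $\eta_{n,j}\to\eta_j$ for all $j$, and $\sum\eta_j<\infty$. Choose $J_n\to\infty$ so slowly that $\sum_{j\le J_n}|\eta_{n,j}-\eta_j|\to0$. Then \eqref{tails} holds.

Remove the first $J_n$ eigenvalues of $w_n$, or all of them if there are fewer. The resulting flat solution $\tilde w_n$ has only eigenvalues with $\Im z\le M(u_0)/(4J_n)$. By Lemma~\ref{lem:morawetz}, there are $t_n\in\mathcal B\cap[s_n,s_n+n]$ with $\|\tilde w_n(t_n-s_n)\|_\infty\to0$. By Lemma~\ref{lem:pure}, all local limits of translates of $w_n(t_n-s_n)$ are multisolitons. For $|y_n|\ge R_n$, these are also the local limits of $u(t_n,\cdot+y_n)$.
\end{proof}

\section{Solutions of small mass}\label{sec:small}

Suppose that (G) holds and that $H$ has an eigenvalue, with normalized real eigenfunction $\varphi_0$. By \cite[Proposition 1.1]{CM}, for small $\beta\in\C$ there are solutions of
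\[
 (H+\omega(|\beta|))\mathcal Q[\beta]=2|\mathcal Q[\beta]|^2\mathcal Q[\beta],\qquad \mathcal Q[e^{i\theta}\beta]=e^{i\theta}\mathcal Q[\beta].
\]
They depend on $\beta$ in a $C^1$ manner in an exponentially weighted $H^1$ space, with $\mathcal Q[0]=0$ and $D\mathcal Q[0]\beta=\beta\varphi_0$. We reparametrize so that $\langle\mathcal Q[\beta],\varphi_0\rangle=\beta$, and put $\beta(t)=\langle u(t),\varphi_0\rangle$. Then $q=u-\mathcal Q[\beta]$ is orthogonal to $\varphi_0$. If there is no eigenvalue, we put $\varphi_0=0$ and $q=u$.

\begin{prop}\label{prop:small}
Under the hypotheses of Theorem~\ref{thm:small}, $q(t)\to0$ locally, and $\mu[q(t)]$ and $|\beta(t)|$ converge as $t\to\infty$.
\end{prop}

The local decay argument combines the virial inequality of \cite{KMM} with Kato smoothing \cite{Mi}, following \cite{CM}. We give the details because only the mass $M=\|u_0\|_2^2$ is small here. In this section, only constants denoted $C_*$ may depend on the $H^1$ norm of the solution.

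\begin{proof}
\emph{Step 1: the equation.} Fix a small $c>0$. In case (G), choose it so that $V$, $V'$, $\varphi_0$ and $D\mathcal Q$ are $O(e^{-4c|x|})$. For large $A$ put
\[
 \zeta=e^{-\jb x/A},\qquad\varphi=\int_0^x\zeta^2,\qquad h=\zeta q,\qquad X=\|h_x\|_2^2+|h(0)|^2.
\]
Then $|h|^2\lesssim\jb xX$, so $|q|\lesssim e^{c|x|}X^{1/2}$. Write $\zeta|q|^2=\zeta^{-1}|h|^2$. Integrating by parts, with $|\int_0^x\zeta^{-1}|\lesssim A\zeta^{-1}$, and then integrating $(\zeta^{-1}|h|^2)_x$, we find
\begin{equation}\label{kmm}
 \int\zeta|q|^2\lesssim AM^{1/2}\|h_x\|_2,\qquad\sup_x\zeta|q|^2\lesssim M^{1/2}\|h_x\|_2.
\end{equation}
The function $q$ solves $iq_t+q_{xx}+2|q|^2q=Vq+F$, where
\[
 F=-iD\mathcal Q[\beta](\dot\beta-i\omega\beta)-2(|u|^2u-|\mathcal Q|^2\mathcal Q-|q|^2q).
\]
By \eqref{kmm}, the second term is $O(Me^{-3c|x|}X^{1/2})$. Pairing the equation with $\varphi_0$ gives $|\dot\beta-i\omega\beta|\lesssim MX^{1/2}$. Hence
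\begin{equation}\label{F}
 |F|\lesssim Me^{-3c|x|}X^{1/2}.
\end{equation}

\emph{Step 2: the virial inequality.} Let $\mathcal V=-\int\varphi V'|q|^2$, or $\mathcal V=\gamma|h(0)|^2$ if $V=\gamma\delta_0$. The virial identity, justified by mollification, is
\[
 \frac d{dt}\Im\int\varphi\bar qq_x=2\|h_x\|_2^2+\mathcal V-\frac1A\int\frac{|h|^2}{\jb x^3}-\int\zeta^2|q|^4+\Re\int F(2\varphi\bar q_x+\varphi'\bar q).
\]
By \eqref{kmm} and \eqref{F},
\begin{equation}\label{virial}
 \int_0^T(2\|h_x\|_2^2+\mathcal V)\,dt\le C_*A+C(A^{-1}+AM)\int_0^TX\,dt.
\end{equation}
In case (R), $\mathcal V\ge0$ and $X\lesssim\|h_x\|_2^2+\mathcal V$, uniformly in $A\ge1$. Taking $A$ large and then $M$ small, we obtain $X,\mathcal V\in L^1(0,\infty)$.

\emph{Step 3: smoothing in case (G).} Put $Y=\int e^{-3c|x|}|q|^2$. Then $|\mathcal V|\lesssim Y$ and $X\lesssim\|h_x\|_2^2+Y$. For $A$ large and $M$ small, \eqref{virial} gives
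\begin{equation}\label{XY}
 \int_0^TX\le C_*A+C\int_0^TY.
\end{equation}
For $\Im k\ge0$, the Jost solutions $f_\pm$ of $H$ satisfy
\[
 |e^{\mp ikx}f_\pm|+\jb k^{-1}|e^{\mp ikx}f_\pm'|\lesssim1+\max(\mp x,0).
\]
Since $V$ is generic, their Wronskian has modulus $\gtrsim\jb k$ away from the eigenvalue \cite{DT}. Let $P_c$ be the projection onto $\varphi_0^\perp$. It follows that the kernel $\mathcal K$ of $(H-k^2)^{-1}P_c$ satisfies
\[
 |\mathcal K(x,y)|\lesssim\jb x,\qquad|\partial_y\mathcal K(x,y)|\le C_A\jb x\quad\text{for }|y|\le3A,
\]
uniformly in $k$. Near the eigenvalue, these bounds follow from the maximum principle. Now use Plancherel's theorem in time, Minkowski's inequality and $L^1\subset H^{-1}$. For $G_1,G_2$ supported in $|x|\le2A$, we obtain
\begin{equation}\label{kato}
 \Big\|\jb x^{-2}\int_0^te^{-i(t-s)H}P_c(G_1+G_2)\,ds\Big\|_{L^2_tL^2_x}\le C\|G_1\|_{L^1_xL^2_t}+C_A\|G_2\|_{L^2_tL^1_x},
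\end{equation}
with all time norms taken on $[0,T]$.

Let $\chi_A=\chi(x/A)$, where $\chi=1$ on $[-1,1]$ and $\supp\chi\subset[-2,2]$. Then $(i\partial_t-H)(\chi_Aq)=G_1+G_2$, with
\[
 G_1=2\chi_A'q_x+\chi_A''q,\qquad G_2=\chi_A(F-2|q|^2q).
\]
On $|x|\le2A$ we have $|q|\lesssim(AX)^{1/2}$ and $|q_x|\lesssim|h_x|+(X/A)^{1/2}$. Therefore
\[
 \|G_1\|_{L^1_xL^2_t}^2\lesssim A^{-1}\int_0^TX,\qquad\|G_2\|_{L^2_tL^1_x}^2\le C_AM^2\int_0^TX.
\]
Since $q\perp\varphi_0$, we also have $Y\lesssim\|\jb x^{-2}P_c(\chi_Aq)\|_2^2+e^{-cA}X$. Apply \eqref{kato} to $\chi_Aq$ multiplied by a time cutoff that vanishes at $t=0$ and equals $1$ for $t\ge1$. This gives
\[
 \int_0^TY\le C_A+(CA^{-1}+C_AM^2)\int_0^TX.
\]
Together with \eqref{XY}, this yields $X\in L^1(0,\infty)$ for $A$ large and $M$ small.

\emph{Step 4: convergence.} The local mass of $q$ is now integrable in time. It is also uniformly continuous, so $q(t)\to0$ locally.

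Let $\eta\ge1$. Then $q_\eta\lesssim e^{c|x|}X^{1/2}$. In case (G) and for the delta potential we take $V=V_1$, and \eqref{F} gives $\int q_\eta\,d\mathcal F\lesssim X$. In the remaining case we take $V=V_2$, and
\[
 \int q_\eta\,d\mathcal F=\int|V'|q_\eta^2\lesssim\int\jb x^{-1-\alpha}|q|^2\lesssim X+\mathcal V.
\]
By Lemma~\ref{lem:transport}(a), $a(\lambda;q(t))$ converges for $\eta\ge1$, and hence in $\C_+$ by Vitali's theorem. So $\mu[q(t)]$ converges, and by tightness so does $M(q(t))$. Since $q\to0$ locally, $\|\mathcal Q[\beta(t)]\|_2^2=M-M(q(t))+o(1)$ converges. This quantity is a strictly increasing function of $|\beta|$, so $|\beta(t)|$ converges.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:small}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:limit} and its reflection give measures $\mu^\pm$ on $\{\pm v(z)>0\}$. Put $\mu_\infty=\mu^++\mu^-$. Call $v\ne0$ \emph{admissible} if $\mu_\infty(\Gamma_v)=0$; this excludes only countably many values. An interval is admissible if its finite endpoints are.

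\emph{Part (i).} Let $v>0$ be admissible, let $t_n\to\infty$, and let $y_n\sim vt_n$ be quiet at time $t_n$. Then $\mu_{t_n,y_n}$ converges to the restriction of $\mu_\infty$ to $\{v(z)>v\}$. By quietness, $u(t_n)\one_{x>y_n}$ is within $o(1)$ in $L^2$ of a bounded sequence in $H^1$. So the total masses converge. We can choose $y_n$ on either side of $vt_n$, and therefore
\[
 \int_{x>vt_n}|u(t_n)|^2\to\mu_\infty(\{v(z)>v\}).
\]
In particular, the mass between $vt_n$ and $y_n$ tends to zero. The same holds on the left, and (i) follows.

\emph{Part (ii).} Pass to a subsequence along which $u(t_n)\rightharpoonup U$, and along which $q_n=u(t_n)-U$ satisfies $\mu[q_n]\to\mu_*$. Choose quiet points $y_n^\pm\to\pm\infty$ so slowly that $y_n^\pm=o(t_n)$ and $q_n\to0$ in $L^2(y_n^-,y_n^+)$. Outside this interval, $q_n-u(t_n)\to0$ in $L^2$. Cutting at $y_n^\pm$ and applying Proposition~\ref{prop:limit} with $v=0$, we find that
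\begin{equation}\label{off}
 \mu_*=\mu_\infty\quad\text{off }\Gamma_0.
\end{equation}
In particular $\mu_\infty$ has a finite second moment. Cutting also at quiet points near $vt_n$ gives, for every admissible interval $I$,
\begin{equation}\label{sorted}
 \mu[q_n\one_{x/t_n\in I}]\to\mu_*|_{\{v(z)\in I\}}.
\end{equation}

We now use the profile decomposition in $H^1(\R)$ \cite{Ge,HK}. Along a subsequence, there are at most countably many nonzero local limits $S^k=\lim q_n(\cdot+x_n^k)$, with mutually diverging centers. The remainders $r_n^K=q_n-\sum_{k\le K}S^k(\cdot-x_n^k)$ satisfy
\[
 \sup_K\limsup_n\|r_n^K\|_{H^1}<\infty,\qquad\lim_K\limsup_n\|r_n^K\|_\infty=0.
\]
Since $q_n\to0$ locally, $|x_n^k|\to\infty$. By \eqref{speed}, $x_n^k/t_n$ is bounded, and we may assume that it converges to some $v^k$. Apply Lemma~\ref{lem:dec}(a) to \eqref{sorted}, with intervals shrinking to $v^k$. This gives
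\begin{equation}\label{line}
 \mu[S^k]\le\mu_*|_{\Gamma_{v^k}}.
\end{equation}
So $S^k$ is a cluster of velocity $v^k$, and $v^k$ is not admissible.

Fix a countable dense set of admissible velocities. Apply Lemma~\ref{lem:dec}(a) repeatedly, and let $K_n$ increase slowly enough to the number of profiles. Then $r_n=r_n^{K_n}$ is bounded in $H^1$, $\|r_n\|_\infty\to0$, and
\begin{equation}\label{rad}
 \mu[r_n\one_{x/t_n\in I}]\to\sigma_*|_{\{v(z)\in I\}},\qquad\sigma_*:=\mu_*-\sum_k\mu[S^k],
\end{equation}
for $I=\R$ and for all intervals with finite endpoints in the chosen set. By Lemma~\ref{lem:dec}(b), $\sigma_*$ is carried by $\R$. The clusters therefore exhaust the eigenvalues of $\mu_*$. With \eqref{off}, this proves the assertion about the $z_j$.

No mass is lost in \eqref{rad} for $I=\R$, and hence none is lost for any $I$. By Lemma~\ref{lem:dec}(b), the Fourier transform of $r_n\one_{x/t_n\in I}$ is thus $o(1)$ in $L^2(\{2k\notin I\})$. Decomposing $r_n$ along a finite partition into such intervals proves \eqref{outgoing} for step functions $g$. Uniform approximation gives it for $g\in C_c(\R)$.

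\emph{Part (iii).} Let $\mathcal S$ be the set of multisolitons $S$, including $0$, with $\mu[S]\le\mu_\infty$. It is bounded in $H^1$. Local limits of elements of $\mathcal S$ are multisolitons. To see this, remove their eigenvalues in order of decreasing imaginary part until the remaining mass tends to zero, and apply Lemma~\ref{lem:pure}. Condition \eqref{tails} holds because all these eigenvalues belong to the fixed summable family $(z_j)$.

For $\epsilon>0$ consider the open set
\[
 \mathcal B_\epsilon=\{t>0:\mathrm d(u(t,\cdot+y),\mathcal S)>\epsilon\text{ for some }|y|>\epsilon t\}.
\]
Suppose that it has positive upper density. Proposition~\ref{prop:density}, with $\tau(R)=R/\epsilon$, then produces $t_n\in\mathcal B_\epsilon$ and corresponding points $y_n$ such that $u(t_n,\cdot+y_n)$ converges locally to a multisoliton $S$. The argument for \eqref{line}, together with \eqref{off}, shows that $S\in\mathcal S$. This is a contradiction.

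Each $\mathcal B_\epsilon$ thus has density zero. A diagonal argument gives a set $\cG$ of density one that meets every $\mathcal B_\epsilon$ in a bounded set. If $t_n\in\cG$ and $v^k\ne0$, then $\mathrm d(S^k,\mathcal S)=0$, so $S^k$ is a multisoliton. If $\sigma_\infty$ has no atoms, the same conclusion follows from \eqref{line} for arbitrary $t_n$. In either case $\sigma_*=\sigma_\infty$ on $\R\setminus\{0\}$. The limit of $|\hat r_n|^2$ is then given by \eqref{rad} and Lemma~\ref{lem:dec}(b).

\emph{Part (iv).} If the velocities are distinct and $t_n\in\cG$, each $S^k$ with $v^k\ne0$ has exactly one eigenvalue. It is therefore some $Q_{z_j}$, up to phase and translation, and each $j$ occurs once. The series of solitons converges uniformly, since $\sum\|Q_{z_j}\|_\infty=2\sum\Im z_j<\infty$. The function $U$ and each cluster with $v^k=0$ tend to zero on $|x|\ge\delta t_n$. Hence
\[
 \inf_{(\theta_j,x_j)}\Big[\sum_{l\ge1}2^{-l}\Big\|u(t)-\sum_je^{i\theta_j}Q_{z_j}(\cdot-x_j)\Big\|_{L^\infty(|x|\ge t/l)}
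 +\sum_j2^{-j}\min\Big(1,\Big|\frac{x_j}t-v(z_j)\Big|\Big)\Big]
\]
tends to zero along a subsequence of every sequence $t_n\to\infty$ in $\cG$. So it tends to zero in $\cG$. We take $\theta_j(t),x_j(t)$ to be approximate minimizers.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
By Proposition~\ref{prop:small}, $|\beta(t)|$ and $\mu[q(t)]$ converge, and the limit measure has the stated mass. In the proof of (ii) we now have $U=\lim\mathcal Q[\beta(t_n)]$ and $q_n-q(t_n)\to0$ in $H^1$. Thus $\mu_*=\lim\mu[q(t)]$ does not depend on the sequence. By \eqref{off} it extends $\mu_\infty$, and we use the same name for it. This gives (ii) in the stronger form.

For (iii), define $\mathcal S$ using the extended measure, and put
\[
 \mathcal B_\epsilon=\{t>0:\mathrm d(q(t,\cdot+y),\mathcal S)>\epsilon\text{ for some }y\in\R\}.
\]
Choose $\tau(R)$ so that $|q(t,x)|\le1/R$ for $t\ge\tau(R)$ and $|x|\le2R$. Suppose that $\mathcal B_\epsilon$ has positive upper density, and take $t_n$ and $R_n$ from Proposition~\ref{prop:density}. Since $0\in\mathcal S$, the corresponding points satisfy $|y_n|\ge R_n$ for large $n$. At these points $q$ and $u$ have the same local limits, and we reach the same contradiction as before. The rest of the proofs of (iii) and (iv) now applies to all clusters, including those of velocity zero, with $q$ in place of $u$ and with the norm of $L^\infty(\R)$.
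\end{proof}

\begin{thebibliography}{99}
\bibitem{BLM} D. Bilman, L. Ling, P. D. Miller, Extreme superposition: rogue waves of infinite order and the Painlev\'e-III hierarchy, \emph{Duke Math. J.} 169 (2020).
\bibitem{BM} D. Bilman, P. D. Miller, General rogue waves of infinite order: exact properties, asymptotic behavior, and effective numerical computation, arXiv:2408.05390.
\bibitem{BJM} M. Borghese, R. Jenkins, K. McLaughlin, Long time asymptotic behavior of the focusing nonlinear Schr\"odinger equation, \emph{Ann. Inst. H. Poincar\'e C} 35 (2018).
\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger Equations}, AMS, 2003.
\bibitem{Ch} G. Chen, Long-time dynamics of small solutions to 1d cubic nonlinear Schr\"odinger equations with a trapping potential, arXiv:2106.10106.
\bibitem{CLT} G. Chen, J. Liu, Y. Tian, Perturbation of the nonlinear Schr\"odinger equation by a localized nonlinearity, arXiv:2508.11463.
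\bibitem{CP1} G. Chen, F. Pusateri, The 1-dimensional nonlinear Schr\"odinger equation with a weighted $L^1$ potential, \emph{Anal. PDE} 15 (2022).
\bibitem{CP2} G. Chen, F. Pusateri, On the 1d cubic NLS with a non-generic potential, arXiv:2205.01487.
\bibitem{XC} X. Chen, Failure of fixed-profile modified scattering and generalized modified scattering for the 1D defocusing cubic NLS, arXiv:2608.02534.
\bibitem{CGT} J. Colliander, M. Grillakis, N. Tzirakis, Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations, \emph{Comm. Pure Appl. Math.} 62 (2009).
\bibitem{CM} S. Cuccagna, M. Maeda, On small energy solutions of the nonlinear Schr\"odinger equation in 1D with a generic trapping potential with a single eigenvalue, arXiv:2409.20191.
\bibitem{DP} P. Deift, J. Park, Long-time asymptotics for solutions of the NLS equation with a delta potential and even initial data, \emph{Int. Math. Res. Not.} (2011).
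\bibitem{DT} P. Deift, E. Trubowitz, Inverse scattering on the line, \emph{Comm. Pure Appl. Math.} 32 (1979).
\bibitem{DZ} P. Deift, X. Zhou, Perturbation theory for infinite-dimensional integrable systems on the line. A case study, \emph{Acta Math.} 188 (2002).
\bibitem{De} J.-M. Delort, Modified scattering for odd solutions of cubic nonlinear Schr\"odinger equations with potential in dimension one, hal-01396705.
\bibitem{DG} J. Derezi\'nski, C. G\'erard, \emph{Scattering Theory of Classical and Quantum $N$-Particle Systems}, Springer, 1997.
\bibitem{DM} B. Dodson, J. Murphy, A new proof of scattering below the ground state for the non-radial focusing NLS, \emph{Math. Res. Lett.} 25 (2018).
\bibitem{Ge} P. G\'erard, Description du d\'efaut de compacit\'e de l'injection de Sobolev, \emph{ESAIM Control Optim. Calc. Var.} 3 (1998).
\bibitem{GPR} P. Germain, F. Pusateri, F. Rousset, The nonlinear Schr\"odinger equation with a potential, \emph{Ann. Inst. H. Poincar\'e C} 35 (2018).
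\bibitem{HJW} A. Hassell, Q. Jia, X. Wu, Scattering in spacetime cones for the nonlinear Schr\"odinger equation, arXiv:2610.29265.
\bibitem{HK} T. Hmidi, S. Keraani, Blowup theory for the critical nonlinear Schr\"odinger equations revisited, \emph{Int. Math. Res. Not.} (2005).
\bibitem{HMZ} J. Holmer, J. Marzuola, M. Zworski, Fast soliton scattering by delta impurities, \emph{Comm. Math. Phys.} 274 (2007).
\bibitem{KN} D. J. Kaup, A. C. Newell, Solitons as particles, oscillators, and in slowly changing media: a singular perturbation theory, \emph{Proc. Roy. Soc. London A} 361 (1978).
\bibitem{KT1} H. Koch, D. Tataru, Conserved energies for the cubic nonlinear Schr\"odinger equation in one dimension, \emph{Duke Math. J.} 167 (2018).
\bibitem{KT2} H. Koch, D. Tataru, Multisolitons for the cubic NLS in 1-d and their stability, \emph{Publ. Math. IH\'ES} 140 (2024).
\bibitem{KMM} M. Kowalczyk, Y. Martel, C. Mu\~noz, Soliton dynamics for the 1D NLKG equation with symmetry and in the absence of internal modes, \emph{J. Eur. Math. Soc.} 24 (2022).
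\bibitem{LS} B. Liu, A. Soffer, The large time asymptotics of nonlinear multichannel Schr\"odinger equations, arXiv:2501.07732.
\bibitem{MS} V. B. Matveev, M. A. Salle, \emph{Darboux Transformations and Solitons}, Springer, 1991.
\bibitem{Mi} T. Mizumachi, Asymptotic stability of small solitary waves to 1D nonlinear Schr\"odinger equations with potential, \emph{J. Math. Kyoto Univ.} 48 (2008).
\bibitem{Na} I. Naumkin, Sharp asymptotic behavior of solutions for cubic nonlinear Schr\"odinger equations with a potential, \emph{J. Math. Phys.} 57 (2016).
\bibitem{PV} F. Planchon, L. Vega, Bilinear virial identities and applications, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 42 (2009).
\bibitem{Po} N. Polneau, Long time behavior of small solutions of NLS with non-generic potentials in one dimension, arXiv:2607.01509.
\bibitem{SS} A. Soffer, G. Stewart, Scattering and localized states for defocusing nonlinear Schr\"odinger equations with potential, arXiv:2402.11366.
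\bibitem{St} G. Stewart, Asymptotics for the cubic 1D NLS with a slowly decaying potential, arXiv:2408.03391.
\bibitem{Tao} T. Tao, A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations, \emph{Dyn. Partial Differ. Equ.} 4 (2007).
\bibitem{ZS} V. E. Zakharov, A. B. Shabat, Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media, \emph{Soviet Phys. JETP} 34 (1972).
\end{thebibliography}
\end{document}
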